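\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Im}{{\operatorname{Im}\,}}
\renewcommand{\Re}{{\operatorname{Re}\,}}

\begin{document}

\title[Lempert's theorem for manifolds with a holomorphic mean]{Lempert's theorem and the pluricomplex Poisson kernel for manifolds with a holomorphic mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a taut complex manifold $X$ is a holomorphic retract of a convex domain in a Banach space if and only if it has a holomorphic mean, that is, a symmetric holomorphic map $m\colon X\times X\to X$ with $m(x,x)=x$. Lempert's theorem holds on every such manifold. We also show that a mean exists, and Lempert's theorem holds, whenever $X$ has an exhaustion which is strictly convex for some holomorphic affine connection, flat or not. As applications, we extend the Poisson-horofunction formula and the reproducing formula for the pluricomplex Poisson kernel to strongly pseudoconvex domains with a mean, and we prove Lempert's theorem on the universal cover of a thin Grauert tube over any compact real-analytic manifold of negative curvature. Finally, in every dimension $n\geq2$ we obtain strongly pseudoconvex domains which satisfy Lempert's theorem and are not biholomorphic to any $\C$-convex domain.
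\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two points $z,w$ of a complex manifold $X$ can be compared by means of bounded holomorphic functions, of negative plurisubharmonic functions, or of analytic discs. One obtains respectively the Carath\'eodory pseudodistance $c_X(z,w)$, the pluricomplex Green function $G_w(z)$ and the Lempert function $\ell_X(z,w)$. The Schwarz lemma gives
\begin{equation}\label{sandwich}
\log\tanh (c_X(z,w)/2)\leq G_w(z)\leq\log\tanh(\ell_X(z,w)/2),
\end{equation}
and the Kobayashi pseudodistance $k_X$ lies between $c_X$ and $\ell_X$. We call $X$ a \emph{Lempert manifold} if $c_X=\ell_X$. On such a manifold pluripotential theory and the geometry of the Kobayashi distance determine each other.

\subsection{Lempert's theorem}
Lempert proved that $c_D=\ell_D$ for convex domains \cite{Lem81,Lem82} and for smooth strongly linearly convex domains \cite{Lem84}. The convex case was extended to infinite dimension by Dineen--Timoney--Vigu\'e \cite{DTV}. The conclusion of this theorem is biholomorphically invariant, while its hypotheses refer to the affine or projective structure of the ambient space.

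The symmetrized bidisc is a Lempert manifold which cannot be exhausted by domains biholomorphic to convex ones \cite{AY,Cos,Edi}. The same holds for the tetrablock \cite{EKZ} and for certain smooth domains \cite{PZ}. However, all these domains are \emph{$\C$-convex} \cite{NPZ08,Zwo,PZ}: their nonempty intersections with complex lines are connected and simply connected. Kosi\'nski--Zwonek \cite{KZ} found further Lempert manifolds among the algebraic surfaces of the tridisc. To our knowledge, no taut Lempert domain was known to be biholomorphically inequivalent to all $\C$-convex domains.

\subsection{The pluricomplex Poisson kernel}
The boundary counterpart of $G_w$ is the pluricomplex Poisson kernel $\Omega_\xi$, a negative maximal plurisubharmonic function with a simple pole at a point $\xi\in\partial D$. It was constructed on strongly convex domains by Bracci, Patrizio and Trapani \cite{BP,BPT}, on strongly linearly convex domains by Huang--Wang \cite{HW} (see also \cite{Wang}), and on convex domains of finite type by Arosio--Bracci--Fiacchi \cite{ABF}. In the convex case $-\Omega_\xi$ is the normal derivative of the Green function, $|\Omega_\xi|^n$ gives the density of Demailly's pluriharmonic measure \cite{Dem}, and $-\log|\Omega_\xi|$ is a horofunction of the Kobayashi distance.

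On a general strongly pseudoconvex domain the kernel still exists \cite{BST}. But the Green function need not be symmetric \cite{BD}, and \cite[Section 10]{ABF} shows that the relation with horofunctions can fail. One is thus led to ask for an intrinsic property of convex domains which accounts for this theory.

\subsection{Holomorphic means and holomorphic connections}
We show that the existence of midpoints is such a property. A \emph{holomorphic mean} on $X$ is a holomorphic map $m\colon X\times X\to X$ such that
$$m(x,x)=x,\qquad m(x,y)=m(y,x),\qquad x,y\in X.$$
The notion goes back to Aumann \cite{Aum}; see \cite{Eck} for its topological version. Our main result reads as follows.

\begin{theorem}\label{main}
Let $X$ be a taut complex manifold. The following are equivalent:
\begin{enumerate}
\item $X$ has a holomorphic mean;
\item $X$ is a holomorphic retract of a convex domain in a complex Banach space.
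\end{enumerate}
If they hold, then $c_X=k_X=\ell_X$, any two points of $X$ lie on a complex geodesic with a holomorphic left inverse, and $G_w(z)=\log\tanh(k_X(z,w)/2)$.
\end{theorem}

Means can be produced from a differential inequality. In the next statement the flat connection of $\C^n$ is replaced by an arbitrary holomorphic affine connection. Nothing is assumed on its curvature or on its conjugate points.

\begin{theorem}\label{connection}
Let $X$ be a complex manifold with a holomorphic affine connection $\nabla$ and a $C^2$-smooth strictly $\nabla$-convex exhaustion $u$. Then
\begin{enumerate}
\item any two points of $X$ are joined by a unique $\nabla$-geodesic, and its midpoint defines a holomorphic mean;
\item $X$ is a Lempert manifold;
\item for $\min u<c<\sup u$, the domain $\{u<c\}$ is a holomorphic retract of a bounded convex domain in some $\C^N$.
\end{enumerate}
\end{theorem}

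We give three applications. The first one carries the conclusions of \cite[Theorems 1.1 and 1.2]{ABF} over to strongly pseudoconvex domains with a mean. Here $n_\xi$ is the outer unit normal, $\delta_D$ is the Euclidean distance from $\partial D$, and the remaining notation is recalled in Section \ref{secpoisson}.

\begin{theorem}\label{poisson}
Let $D\subset\C^n$ be a bounded strongly pseudoconvex domain with $C^\infty$-smooth boundary which has a holomorphic mean. Then for all $\xi\in\partial D$ and $z,p\in D$,
\begin{enumerate}
\item $\Omega_\xi(z)=-\frac{\partial G_z}{\partial n_\xi}(\xi)$;
\item $d\mu_z(\xi)=(2\pi)^{-n}|\Omega_\xi(z)|^n\omega_{\partial D}(\xi)$;
\item $\lim_{w\to\xi}[k_D(z,w)+\log\delta_D(w)]=-\log(|\Omega_\xi(z)|/2)$;
\item $\lim_{w\to\xi}[k_D(z,w)-k_D(p,w)]=\log|\Omega_\xi(p)|-\log|\Omega_\xi(z)|$.
\end{enumerate}
\end{theorem}

The second one gives a family of Lempert manifolds coming from Riemannian geometry.

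\begin{theorem}\label{grauert}
Let $M$ be a compact real-analytic Riemannian manifold with negative sectional curvature. For all sufficiently small $r>0$, the universal cover of the Grauert tube $T^rM$ has a holomorphic mean and is a Lempert manifold.
\end{theorem}

The third one shows that our results cannot be reduced to the classical ones by a change of coordinates. It also shows that a retract of a convex domain need not be biholomorphic to a convex domain.

\begin{theorem}\label{example}
For every $n\geq2$ there exists a bounded strongly pseudoconvex domain $D\subset\C^n$ with real-analytic boundary such that
\begin{enumerate}
\item $D$ is a holomorphic retract of a bounded convex domain in some $\C^N$, and hence $c_D=\ell_D$;
\item $D$ is not biholomorphic to a $\C$-convex domain, and is not an increasing union of domains biholomorphic to $\C$-convex ones.
\end{enumerate}
Properties {\rm(1)} and {\rm(2)} persist under $C^2$-small perturbations of $\partial D$.
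\end{theorem}

Let us describe the idea of the proofs. In a convex domain, the vector field $z\mapsto x-z$ points inward along the boundary and vanishes only at $x$. From a mean, or from a connection, we build holomorphic vector fields $V_x$ with the same two properties, depending holomorphically on $x$. Inward pointing holomorphic vector fields form a \emph{convex} cone. Since zeros of holomorphic vector fields have positive index, each element of this cone has exactly one zero. The map sending a field to its zero is the retraction we are looking for, and the classical theorem of Lempert is then applied to the cone.

Recovering a point as the zero of an average of vector fields is the idea behind the Riemannian center of mass \cite{Kar}. Cones of inward pointing fields are familiar from the theory of holomorphic semigroups, see \cite{BCD}. We do not claim that a mean is necessary for $c_X=\ell_X$, and Theorem \ref{poisson} does not address weakly pseudoconvex boundary points.

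\section{Preliminaries}

All manifolds are connected and of positive dimension. We identify the real and the holomorphic tangent bundles. As in \cite{ABF}, the Poincar\'e distance is normalized by $k_\D(0,t)=\log\frac{1+t}{1-t}$. Thus
\begin{align*}
c_X(z,w)&=\sup\{k_\D(f(z),f(w)): f\colon X\to\D \text{ holomorphic}\},\\
\ell_X(z,w)&=\inf\{k_\D(0,t): \varphi\colon\D\to X\text{ holomorphic},\ \varphi(0)=z,\ \varphi(t)=w\}.
\end{align*}
The manifold $X$ is \emph{taut} if every sequence of holomorphic maps $\D\to X$ has a subsequence which converges locally uniformly or is compactly divergent. The same then holds for maps from any complex manifold. Taut manifolds are Kobayashi hyperbolic, and smooth bounded pseudoconvex domains are taut. We refer to \cite{JP,Kob} for these facts.

\begin{definition}[Retracts]
The manifold $X$ is a \emph{holomorphic retract} of a domain $\mathscr C$ if there are holomorphic maps $\iota\colon X\to\mathscr C$ and $\pi\colon\mathscr C\to X$ with $\pi\circ\iota=\id_X$.
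\end{definition}

\begin{theorem}[Lempert \cite{Lem81,Lem82}, see also \cite{JP}]\label{lempert}
Every convex domain $\mathscr C\subset\C^N$ satisfies $c_{\mathscr C}=\ell_{\mathscr C}$.
\end{theorem}

\begin{remark}\label{basic}
We will use the following elementary facts.
\begin{enumerate}
\item A holomorphic retract of a Lempert manifold is a Lempert manifold, because holomorphic maps decrease both $c$ and $\ell$.
\item If $X$ is an increasing union of domains $U_j$, then $c_{U_j}\to c_X$ by Montel's theorem, while $\ell_X\leq\ell_{U_j}$. Hence $X$ is a Lempert manifold if all the $U_j$ are.
\item Let $X$ be a taut Lempert manifold and $z\neq w$. The extrema defining $c_X(z,w)$ and $\ell_X(z,w)$ are attained by some $f$ and $\varphi$. By the Schwarz--Pick lemma $f\circ\varphi$ is an automorphism of $\D$, so $\varphi$ is a complex geodesic with a left inverse.
\item Let $X$ be taut and let $T\colon X\to X$ be holomorphic with $T(p)=p$ and $dT_p=\theta\,\id$, where $|\theta|<1$. Then the iterates of $T$ converge to $p$ locally uniformly. Indeed they form a relatively compact family, and every limit map equals $p$ near $p$.
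\end{enumerate}
\end{remark}

\begin{definition}[$\nabla$-convexity]
A \emph{holomorphic affine connection} $\nabla$ is a holomorphic connection on $TX$. Its \emph{geodesics} are the solutions, with real parameter, of the local equations $\ddot\gamma+\Gamma_\gamma(\dot\gamma,\dot\gamma)=0$. Here $\Gamma_z$ is complex bilinear and holomorphic in $z$. For a real $C^2$ function $u$, let $\nabla^2u$ be the quadratic form given by $\nabla^2u(\dot\gamma)=(u\circ\gamma)''$ along geodesics. We say that $u$ is \emph{strictly $\nabla$-convex} if $\nabla^2u$ is positive definite everywhere. We say that $u$ is an \emph{exhaustion} if $\{u\leq c\}$ is compact for all $c<\sup u\leq+\infty$.
\end{definition}

\section{A convex cone of vector fields}\label{seccone}

In this section $X$ is any complex manifold, endowed with an auxiliary Hermitian metric.

\begin{definition}[Logarithms and supports]
A \emph{logarithm} on $X$ is a holomorphic map $V\colon X\times X\to TX$, with $V(z,x)\in T_zX$, which vanishes exactly on the diagonal and satisfies
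\begin{equation}\label{firstorder}
V(z,x)=x-z+O(|x-z|^2)
\end{equation}
in local coordinates. We denote by $V_x$ the vector field $V(\cdot,x)$.

Let $U\Subset X$ be a nonempty open set. A \emph{support} of $U$ is a compact set $\mathscr N$ of pairs $(z,\lambda)$, where $z\in\partial U$ and $\lambda$ is a nonzero complex linear form on $T_zX$, such that every $z\in\partial U$ occurs in some pair and
\begin{equation}\label{support}
\Re\lambda(V(z,x))\leq0,\qquad (z,\lambda)\in\mathscr N,\ x\in U.
\end{equation}
A holomorphic vector field $W$ defined near $\overline U$ is \emph{inward} if $\Re\lambda(W(z))<0$ for all $(z,\lambda)\in\mathscr N$.
\end{definition}

\begin{proposition}\label{onezero}
Let $V$ be a logarithm on $X$, and let $U\Subset X$ have a support. Then $V_x$ is inward for all $x\in U$. Moreover, every inward field $W$ has exactly one zero $\pi(W)$ in $U$, and this zero is nondegenerate.
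\end{proposition}

\begin{proof}
Let $(z,\lambda)\in\mathscr N$. The function $x\mapsto\Re\lambda(V(z,x))$ is pluriharmonic on $X$, and it is nonconstant by \eqref{firstorder}. Hence it has no local maximum, and the inequality \eqref{support} is strict. This proves the first claim.

Next, every compact analytic subset of $X$ is finite. Indeed, let $A$ be a connected one and let $z\in A$. The holomorphic map $V(z,\cdot)\colon X\to T_zX$ is constant on $A$ and vanishes only at $z$, so $A=\{z\}$.

Now let $W$ be inward and fix $x\in U$. The fields $W_t=(1-t)V_x+tW$, $t\in[0,1]$, are inward, so they do not vanish on $\partial U$. Their zero sets in $U$ are therefore compact analytic sets, hence finite. By Rouch\'e's theorem, the number of zeros of $W_t$ in $U$, counted with multiplicity, is locally constant in $t$. The only zero of $W_0=V_x$ is $x$, where its differential is $-\id$. Thus $W=W_1$ has a single zero of multiplicity one, that is, a nondegenerate zero.
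\end{proof}

By the implicit function theorem, if an inward field depends holomorphically on a parameter in a Banach space, then so does its zero. Notice also that $\pi(V_x)=x$.

\begin{corollary}\label{boundedlempert}
Under the assumptions of Proposition \ref{onezero}, the set $U$ is connected and is a Lempert manifold.
\end{corollary}

\begin{proof}
Let $x,y\in U$. The path $t\mapsto\pi((1-t)V_x+tV_y)$ joins them in $U$, so $U$ is connected.

Let $\mathscr H$ be the separable Hilbert space of square integrable holomorphic vector fields on a relatively compact neighborhood of $\overline U$. The inward fields form an open convex set $\mathscr C\subset\mathscr H$. Choose increasing finite dimensional subspaces $F_N\subset \mathscr H$, containing $V_x$ and $V_y$, with dense union. Let $P_N$ be the orthogonal projection onto $F_N$ and set $\mathscr C_N=\mathscr C\cap F_N$.

Let $B\Subset U$ be a domain containing $x$ and $y$. The set $\{V_a:a\in\overline B\}$ is a compact subset of $\mathscr C$, and $P_N\to\id$ uniformly on it. So for large $N$ the holomorphic map $a\mapsto P_NV_a$ sends $B$ into $\mathscr C_N$, and it sends $x,y$ to $V_x,V_y$. Since $\pi\colon\mathscr C_N\to U$ is holomorphic, Theorem \ref{lempert} yields
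$$\ell_U(x,y)\leq\ell_{\mathscr C_N}(V_x,V_y)=c_{\mathscr C_N}(V_x,V_y)\leq c_B(x,y).$$
Letting $B$ increase to $U$ we obtain $\ell_U\leq c_U$.
\end{proof}

\begin{theorem}\label{global}
Let $V$ be a logarithm on $X$. Assume that $X$ is the union of nonempty open sets $U_1\Subset U_2\Subset\cdots$, and that each $U_j$ has a support $\mathscr N_j$. Then $X$ is a Lempert manifold, and it is a holomorphic retract of a convex domain in a complex Banach space.
\end{theorem}

\begin{proof}
The first claim follows from Corollary \ref{boundedlempert} and Remark \ref{basic}(2).

Fix $p\in U_1$. By Proposition \ref{onezero} we may rescale the covectors so that $\Re\lambda(V(z,p))=-1$ for all $(z,\lambda)\in\mathscr N_j$ and all $j$. Choose $\varepsilon_j>0$ with $\varepsilon_j|V|\leq1$ on $\overline{U_j}\times\overline{U_j}$. Let $E$ be the Banach space of holomorphic vector fields $W$ on $X$ for which
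$$\|W\|:=\sup_j\ \max\Big\{\varepsilon_j\max_{\overline{U_j}}|W|,\ \max_{(z,\lambda)\in\mathscr N_j}|\lambda(W(z))|\Big\}$$
is finite. Convergence in $E$ implies locally uniform convergence. The set
$$\mathscr C:=\Big\{W\in E:\ \limsup_{j\to\infty}\ \max_{(z,\lambda)\in\mathscr N_j}\Re\lambda(W(z))<1\Big\}$$
is open and convex. If $W\in\mathscr C$, then $V_p+W$ is inward for $U_j$ for all large $j$. Hence it has exactly one zero $\Pi(W)$ in $X$. This zero is nondegenerate, so $\Pi\colon\mathscr C\to X$ is holomorphic.

Set $\iota(x)=V_x-V_p$. It remains to prove that $\iota$ is a holomorphic map $X\to\mathscr C$, for then $\Pi\circ\iota=\id_X$. Let $K\subset X$ be compact, say $K\subset U_{j_0}$. For $j\geq j_0$ and $(z,\lambda)\in\mathscr N_j$, the holomorphic function $h(x)=\lambda(V(z,x))$ has negative real part on the domain $U_{j_0}$, and $\Re h(p)=-1$. By the Schwarz--Pick lemma there is $C\geq1$, depending only on $K$ and $U_{j_0}$, such that
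\begin{equation}\label{harnack}
|h(x)-h(p)|\leq C,\qquad \Re (h(x)-h(p))\leq 1-1/C,\qquad x\in K.
\end{equation}
The first inequality and the choice of $\varepsilon_j$ bound, uniformly on $K$, the terms with $j\geq j_0$ in $\|\iota(x)\|$. The finitely many other terms are bounded by compactness. Thus $\iota\colon X\to E$ is locally bounded. The norm of $E$ is the supremum of the moduli of a family of linear functionals whose compositions with $\iota$ are holomorphic, so $\iota$ is holomorphic by the Cauchy estimates. Finally, the second inequality in \eqref{harnack} gives $\iota(K)\subset\mathscr C$.
\end{proof}

\section{A taut manifold with a mean is a retract of a convex domain}

Throughout this section $X$ is taut and $m$ is a holomorphic mean on $X$. We write $m_z=m(z,\cdot)$ and denote by $m_z^k$ its $k$-th iterate. Differentiating the two identities which define a mean, we see that both partial differentials of $m$ equal $\frac12\id$ on the diagonal. The logarithm will be the Koenigs linearization of $m_z$ at its fixed point $z$.

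\begin{proposition}\label{koenigs}
The limit
\begin{equation}\label{defV}
V(z,x):=\lim_{k\to\infty}2^k\big(m_z^k(x)-z\big),
\end{equation}
computed in any chart around $z$, defines a logarithm on $X$.
\end{proposition}

\begin{proof}
Let $z$ vary in a compact subset of a chart. Then
$$m_z(x)-z=\tfrac12(x-z)+O(|x-z|^2).$$
If $|x-z|$ is small, it follows that the points $x_k=m_z^k(x)$ satisfy $|x_k-z|\leq(2/3)^k|x-z|$, and hence
$$|2^{k+1}(x_{k+1}-z)-2^k(x_k-z)|\leq C(8/9)^k|x-z|^2.$$
So near the diagonal the limit \eqref{defV} exists locally uniformly and satisfies \eqref{firstorder}. Since $2^k|x_k-z|^2\to0$, it is a tangent vector at $z$ independent of the chart. By Remark \ref{basic}(4), $m_z^k(x)\to z$ for all $z,x\in X$. Thus every point of $X\times X$ has a neighborhood which is sent close to the diagonal by some iterate of $(z,x)\mapsto(z,m_z(x))$. Therefore the limit exists locally uniformly on $X\times X$, it is holomorphic, and
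$$V(z,m_z(x))=\tfrac12V(z,x).$$

Assume that $V(z,x)=0$. Then $V(z,m_z^k(x))=0$ for all $k$, and \eqref{firstorder} implies that $m_z^k(x)=z$ for some large $k$. For this $k$ consider the holomorphic self-map $T(w):=m_w^k(x)$ of $X$. It fixes both $z$ and $x$, and induction on $k$ gives $dT_x=(1-2^{-k})\id$. By Remark \ref{basic}(4) we conclude that $z=x$.
\end{proof}

\begin{lemma}\label{stable}
There are compact sets $L_j$ with union $X$ such that $L_j\subset\operatorname{int}L_{j+1}$ and $m(L_j\times L_j)\subset L_j$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Fix $p\in X$, set $L_0=\{p\}$ and
$$L_{j+1}:=\{\varphi(1/2):\ \varphi\colon\D\to X\text{ holomorphic},\ \varphi(0)\in L_j\}.$$
These sets are compact by tautness. If $\varphi,\psi$ are holomorphic discs then so is $m(\varphi,\psi)$, and hence $m(L_j\times L_j)\subset L_j$ by induction. Every point has a neighborhood $O$ such that any two points of $O$ are the values at $0$ and $1/2$ of a disc in $X$. If $O$ meets $L_j$, then $O\subset L_{j+1}$. Thus $L_j\subset\operatorname{int}L_{j+1}$, and $\bigcup_jL_j$ is both open and closed.
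\end{proof}

\begin{lemma}\label{hassupport}
Let $L\subset X$ be a compact set with nonempty interior $U$ such that $m(L\times L)\subset L$. Then $U$ has a support with respect to the logarithm \eqref{defV}.
\end{lemma}

\begin{proof}
Let $\mathscr N$ be the compact set of all pairs $(z,\lambda)$ with $z\in\partial U$ and $|\lambda|=1$ which satisfy \eqref{support}. We must show that every $z\in\partial U$ occurs in a pair.

Work in a chart around $z$. Since $z\notin\operatorname{int}L$, there are points $a_\nu\notin L$ converging to $z$. Let $z_\nu$ be a point of $L$ nearest to $a_\nu$, and set $e_\nu=(a_\nu-z_\nu)/|a_\nu-z_\nu|$. Then $z_\nu\to z$, and we may assume that $e_\nu\to e$. If $x\in L$, the points
$$m_{z_\nu}^k(x)=z_\nu+2^{-k}V(z_\nu,x)+o(2^{-k})$$
belong to $L$, so they are not closer to $a_\nu$ than $z_\nu$ is. Letting $k\to\infty$ we get $\Re\langle V(z_\nu,x),e_\nu\rangle\leq0$. Letting $\nu\to\infty$ we get $\Re\langle V(z,x),e\rangle\leq0$ for all $x\in L$, as required.
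\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (2) holds, then $m(x,y)=\pi\big(\frac12(\iota(x)+\iota(y))\big)$ is a holomorphic mean. Assume (1). By Proposition \ref{koenigs} and Lemmas \ref{stable} and \ref{hassupport}, we can apply Theorem \ref{global} with $U_j=\operatorname{int}L_j$, $j\geq1$. This gives (2) and $c_X=\ell_X$. The last two assertions follow from Remark \ref{basic}(3) and \eqref{sandwich}.
\end{proof}

\section{Convexity with respect to a holomorphic connection}

In this section $X$, $\nabla$ and $u$ are as in Theorem \ref{connection}, and we fix a Hermitian metric on $X$. A strictly $\nabla$-convex function has no maximum, so every compact set is contained in a compact sublevel set of $u$. Let $p$ be a minimum point of $u$.

\begin{lemma}\label{length}
Let $c<\sup u$. There is $C_0\geq1$ such that every geodesic $\gamma\colon[0,1]\to X$ with endpoints in $\{u\leq c\}$ lies in $\{u\leq c\}$ and satisfies
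$$|\dot\gamma(t)|\leq C_0,\qquad |\dot\gamma(t)|\leq C_0|\dot\gamma(t')|,\qquad t,t'\in[0,1].$$
\end{lemma}

\begin{proof}
The first claim holds since $u\circ\gamma$ is convex. We may assume that $\gamma$ is nonconstant, so that its speed $\sigma=|\dot\gamma|$ never vanishes. By compactness there are $a,C>0$, independent of $\gamma$, with
$$(u\circ\gamma)''\geq a\sigma^2,\qquad|\dot\sigma|\leq C\sigma^2.$$
Write $u\circ\gamma=h(s)$, where $s$ is the arc length. Then $(u\circ\gamma)''=h''\sigma^2+h'\dot\sigma$, whence $h''+C|h'|\geq a$. Setting $b=a/(2C)$, we have $h''\geq a/2$ wherever $|h'|\leq b$. So the domain of $h$ splits into at most three consecutive intervals, on which $h'<-b$, $|h'|\leq b$ and $h'>b$ respectively. The middle one has length at most $4b/a$, and each of the others has length at most $(c-u(p))/b$.

Thus the length of $\gamma$ is bounded by a constant $\Lambda$. Since $|d\log\sigma/ds|\leq C$, any two values of $\sigma$ differ by a factor at most $e^{C\Lambda}$. As $\int_0^1\sigma\,dt\leq\Lambda$, the lemma follows.
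\end{proof}

For a real connection, a convex exhaustion does not prevent conjugate points. For a holomorphic connection it does.

\begin{proposition}\label{endpoint}
Let $\mathscr U\subset TX$ be the set of initial velocities of the geodesics $[0,1]\to X$. Then the map
$$\mathrm{Exp}\colon\mathscr U\to X\times X,\qquad \dot\gamma(0)\mapsto(\gamma(0),\gamma(1)),$$
is a biholomorphism.
\end{proposition}

\begin{proof}
The set $\mathscr U$ is open, and it is connected because its fibers are star-shaped. The geodesic equation is holomorphic, so $\mathrm{Exp}$ is holomorphic. By Lemma \ref{length}, the velocities of the geodesics with endpoints in a given compact set stay in a compact subset of $TX$. Hence $\mathrm{Exp}$ is proper. Each of its fibers is a compact analytic subset of some $T_zX$, and is therefore finite. Thus $\mathrm{Exp}$ is a finite branched covering.

Along a geodesic from $p$ to $p$ the function $u$ is constant, so the geodesic is constant. Hence the fiber over $(p,p)$ consists of the zero vector at $p$, where $\mathrm{Exp}$ is locally biholomorphic. So the covering has degree one.
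\end{proof}

\begin{proof}[Proof of Theorem \ref{connection}]
By Proposition \ref{endpoint}, the geodesic joining two points is unique and depends holomorphically on them. Its midpoint is symmetric in the endpoints by uniqueness. This proves (1).

The map $V:=\mathrm{Exp}^{-1}$ is a logarithm. If $\gamma$ is the geodesic from $z$ to $x$, Taylor's formula gives
\begin{equation}\label{taylor}
du_z(V(z,x))=u(x)-u(z)-\int_0^1(1-t)\nabla^2u(\dot\gamma(t))\,dt.
\end{equation}
Let $u(p)<c<\sup u$ and $D=\{u<c\}$. By \eqref{taylor} we have $du_z(V(z,x))<0$ for $z\in\partial D$ and $x\in D$. So $\{(z,\partial u_z):z\in\partial D\}$ is a support of $D$, and (2) follows from Theorem \ref{global}.

To prove (3), we use $x\mapsto V(p,x)$ to identify $X$ with a domain in $\C^n$. Since $\Gamma_z(iv,iv)=-\Gamma_z(v,v)$, the Levi form of $u$ at $v$ equals $\frac14(\nabla^2u(v)+\nabla^2u(iv))$. Hence $u$ is strictly plurisubharmonic and $X$ is pseudoconvex. By \eqref{firstorder} and Cartan's Theorem B,
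$$V(z,x)=x-z+\sum_{j,k}(x_j-z_j)(x_k-z_k)A_{jk}(z,x)$$
for some holomorphic maps $A_{jk}\colon X\times X\to\C^n$. By \eqref{taylor} and Lemma \ref{length} there is $a>0$ such that
\begin{equation}\label{gap}
du_z(V(z,x))\leq u(x)-u(z)-a|x-z|^2,\qquad z,x\in\overline D.
\end{equation}

Expand $A_{jk}(\cdot,x)$ in an orthonormal basis of the Bergman space of a larger sublevel set. Truncating, we approximate $A_{jk}$ uniformly on $\overline D\times\overline D$ by finite sums $\sum_l a_l(z)b_l(x)$, with $a_l,b_l$ holomorphic near $\overline D$. Let $\widetilde V$ be obtained from $V$ by this substitution. Then $\widetilde V(x,x)=0$. If the approximation is good enough, \eqref{gap} gives
$$du_z(\widetilde V(z,x))\leq u(x)-u(z)<0,\qquad z\in\partial D,\ x\in D.$$
So the fields $\iota(x):=\widetilde V(\cdot,x)$, $x\in D$, are inward, and they form a bounded subset of a finite dimensional space $F$. Let $\mathscr C$ be the set of inward fields in an open ball of $F$ containing $\iota(D)$. This is a bounded convex domain. By Proposition \ref{onezero} the map $\pi\colon\mathscr C\to D$ is well defined and holomorphic, and $\pi\circ\iota=\id_D$.
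\end{proof}

\section{The pluricomplex Poisson kernel of a domain with a mean}\label{secpoisson}

Let $D\subset\C^n$ be a bounded strongly pseudoconvex domain with a $C^\infty$-smooth defining function $\rho$, and let $\xi\in\partial D$. Following \cite{BST}, let $\Omega_\xi$ be the supremum of the negative plurisubharmonic functions $v$ on $D$ such that
$$\limsup_{t\to1^-}v(\gamma(t))(1-t)\leq-2\Re\frac1{\langle\gamma'(1),n_\xi\rangle}$$
for every smooth curve $\gamma$ in $D$ which reaches $\xi=\gamma(1)$ transversally to $\partial D$. Let $\mu_z$ be the pluriharmonic measure of \cite{Dem}, and let $\omega_{\partial D}$ be the restriction to $\partial D$ of $\|d\rho\|^{-n}(dd^c\rho)^{n-1}\wedge d^c\rho$, where $d^c=i(\bar\partial-\partial)$. We need two known results.

\begin{theorem}[Bracci--Saracco--Trapani \cite{BST}]\label{bst}
The function $\Omega_\xi$ is negative and maximal plurisubharmonic on $D$, continuous on $\overline D\setminus\{\xi\}$, and zero on $\partial D\setminus\{\xi\}$. If the Green function of $D$ is symmetric, then statements {\rm(1)} and {\rm(2)} of Theorem \ref{poisson} hold.
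\end{theorem}

\begin{theorem}[B\l ocki \cite{Blo}]\label{blocki}
For every $z\in D$ we have $G_z\in C^{1,1}(\overline D\setminus\{z\})$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{poisson}]
The domain $D$ is taut, so Theorem \ref{main} gives $G_z(w)=\log\tanh(k_D(z,w)/2)$. In particular $G$ is symmetric, and Theorem \ref{bst} yields (1) and (2).

Since $G_z$ vanishes on $\partial D$, Theorem \ref{blocki} and (1) imply that $G_z(w)/\delta_D(w)\to\Omega_\xi(z)$ as $w\to\xi$. Therefore
$$\frac{e^{-k_D(z,w)}}{\delta_D(w)}=\frac{\tanh(-G_z(w)/2)}{\delta_D(w)}\longrightarrow\frac{|\Omega_\xi(z)|}{2},$$
which is (3). Subtracting (3) at $p$ from (3) at $z$ we obtain (4).
\end{proof}

\section{Grauert tubes over negatively curved manifolds}

Let $(M,g)$ be a compact real-analytic Riemannian manifold. We write the points of $TM$ as $(x,y)$ with $y\in T_xM$, and we set $\rho(x,y)=|y|^2$ and $T^rM=\{\rho<r^2\}$. By Guillemin--Stenzel \cite{GS} and Lempert--Sz\H oke \cite{LS}, for small $r$ the \emph{Grauert tube} $T^rM$ has a unique complex structure such that, for every geodesic $\gamma$ of $M$, the map
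\begin{equation}\label{leaf}
t+is\longmapsto\gamma(t+is):=(\gamma(t),s\dot\gamma(t))
\end{equation}
is holomorphic. With this structure $T^rM$ is a complexification of the zero section $M$. Shrinking $r\leq1$, we may assume that $g$ extends to a nondegenerate holomorphic symmetric tensor near $\overline{T^rM}$. Let $\nabla$ be its holomorphic Levi-Civita connection. By the identity principle the maps \eqref{leaf} solve the geodesic equation, so the curves $t\mapsto\gamma(t+is)$ are $\nabla$-geodesics.

A curve $(x(t),y(t))$ in $T^rM$ is a vector field $y$ along a curve $x$ in $M$. We describe its velocity by the pair $(v,\eta)=(\dot x,D_ty)$, where $D_t$ is the covariant derivative of $M$. The equation of $\nabla$-geodesics then takes the form
$$D_tv=A_y(v,\eta),\qquad D_t\eta=B_y(v,\eta),$$
where $A_y,B_y$ are $T_xM$-valued quadratic forms depending smoothly on $(x,y)$. Let $\mathrm R$ be the curvature tensor of $M$. For $y\neq0$ we decompose $v=v^\parallel+v^\perp$ into its components parallel and orthogonal to $y$. The constants below depend only on $M$.

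\begin{lemma}\label{spray}
The following hold:
\begin{enumerate}
\item the coefficients of $A_y$ and $B_y$ are $O(|y|)$;
\item $B_y(v,0)=-\mathrm R(y,v)v+O(|y|^2|v|^2)$;
\item if $y\neq0$, then $A_y(y,0)=0$, and $(y,0)$ lies in the kernel of $\nabla^2\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take normal coordinates centered at a point of $M$, and extend them to holomorphic coordinates $z$. The Christoffel symbols vanish at the origin. The point $(x,y)$ is the value at $i$ of the geodesic with initial data $(x,y)$, so $z=x+iy+O((|x|+|y|)^3)$. A $\nabla$-geodesic passing through the origin has $\ddot z=0$ there. Hence $\ddot x=\ddot y=0$, and since $y=0$ we get $D_tv=D_t\eta=0$. Thus $A_0=B_0=0$.

(2) Along a geodesic of $M$, the linearization of the equation of $\nabla$-geodesics is the complexification of the Jacobi equation. Its imaginary part is $D_t^2y=-\mathrm R(y,v)v$. This identifies the term of $B_y(v,0)$ which is linear in $y$.

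(3) Let $s=|y|$ and let $\gamma$ be the unit speed geodesic with $s\dot\gamma(0)=y$. The $\nabla$-geodesic $\alpha(t)=\gamma(t+is)$ has velocity $(\dot\gamma,0)$ and projects onto $\gamma$. Hence $A_y(y,0)=0$. We claim that, at every point of $\alpha$,
\begin{equation}\label{gauss}
d\rho(w)=2s\,\Im g(w,\dot\alpha)\quad\text{for all tangent vectors } w.
\end{equation}
It is enough to check this at $\alpha(0)$. Write $w=\frac{d}{d\varepsilon}\big|_0\gamma_\varepsilon(is)$, where $\gamma_\varepsilon$ are geodesics of $M$ with $\gamma_0=\gamma$. The corresponding Jacobi field $I$ satisfies $g(I(t),\dot\gamma(t))=a+bt$, where $a\in\R$ and $2b=\frac{d}{d\varepsilon}\big|_0|\dot\gamma_\varepsilon|^2$. By analytic continuation $g(w,\dot\alpha(0))=a+ibs$. On the other hand $d\rho(w)=2s^2b$, and \eqref{gauss} follows.

Now let $\alpha_\varepsilon$ be the $\nabla$-geodesic starting at $\alpha(0)$ with velocity $\dot\alpha(0)+\varepsilon w$, and let $J$ be the Jacobi field of this variation. The function $g(J,\dot\alpha)$ is affine in $t$, hence so is $d\rho(J)$ by \eqref{gauss}. Therefore
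$$\frac{d}{d\varepsilon}\Big|_0\nabla^2\rho(\dot\alpha(0)+\varepsilon w)=\frac{d^2}{dt^2}\Big|_0d\rho(J(t))=0$$
for all $w$, which means that $\dot\alpha(0)=(y/s,0)$ lies in the kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grauert}]
Let the sectional curvature of $M$ be at most $-\kappa<0$. Set
$$\mathscr E:=|\eta|^2+|y|^2|v^\perp|^2,$$
where the last term is $0$ if $y=0$. We first show that, for small $r$,
\begin{equation}\label{twoestimates}
\nabla^2\rho(v,\eta)\geq c\,\mathscr E,\qquad |A_y(v,\eta)|\leq C(|v|+|\eta|)\sqrt{\mathscr E},
\end{equation}
with $c,C>0$ independent of $r$. By continuity we may assume $y\neq0$. By Lemma \ref{spray},
\begin{align*}
\tfrac12\nabla^2\rho(v,\eta)&=\tfrac12\nabla^2\rho(v^\perp,\eta)=|\eta|^2+g(B_y(v^\perp,\eta),y)\\
&\geq|\eta|^2+\kappa|y|^2|v^\perp|^2-C_1|y|\big(|y|^2|v^\perp|^2+|y||v^\perp||\eta|+|y||\eta|^2\big),
\end{align*}
and the last term is $O(r\mathscr E)$. Moreover,
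$$|A_y(v,\eta)|=|A_y(v,\eta)-A_y(v^\parallel,0)|\leq C_1|y|(|v|+|\eta|)(|v^\perp|+|\eta|).$$
This proves \eqref{twoestimates}.

The universal cover of $T^rM$ is $T^r\widetilde M$, where $\widetilde M$ is the universal cover of $M$, and \eqref{twoestimates} holds on it. Fix $o\in\widetilde M$ and let $h=\operatorname{dist}(o,\cdot)^2$. Since $\widetilde M$ is a Hadamard manifold, $h$ is smooth and proper, its Hessian is at least $2g$, and its gradient has length $2\sqrt h$. For $R\geq1$ set
$$u_R(x,y):=\frac{|y|^2}{r^2}+\frac{h(x)}{R^2},\qquad X_R:=\{u_R<1\}.$$
Then $X_R$ is a domain with exhaustion $u_R$. On $X_R$ we have $\sqrt h\leq R$, so \eqref{twoestimates} gives
\begin{align*}
\nabla^2u_R(v,\eta)&\geq\frac{c\,\mathscr E}{r^2}+\frac{2|v|^2}{R^2}-\frac{2C}{R}(|v|+|\eta|)\sqrt{\mathscr E}\\
&\geq\Big(\frac c{r^2}-C^2-2C\Big)\mathscr E+\frac{|v|^2}{R^2}.
\end{align*}
If $r$ is small, this form is positive definite for all $R\geq1$. By Theorem \ref{connection} each $X_R$ is a Lempert manifold, and hence so is their increasing union $T^r\widetilde M$. By uniqueness of geodesics the midpoint maps of the domains $X_R$ extend one another, so they define a holomorphic mean on $T^r\widetilde M$.
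\end{proof}

\section{A counterexample to the converse of Lempert's theorem}

Our example is a smoothing of an analytic polyhedron. The faces of such a polyhedron carry foliations which are respected by biholomorphisms, a principle going back to Remmert--Stein \cite{RS}. Three foliations of a plane domain are always geodesic for a connection, the Blaschke--Chern connection of the web which they form. In general, however, they cannot be straightened simultaneously. Both facts are classical in web geometry \cite{BB}, and we include the short arguments.

Consider the polynomials
$$q(z_1,z_2)=z_1+z_2+\sum_{2\leq i+j\leq10}c_{ij}z_1^iz_2^j,\qquad (c_{ij})\in\C^{63}.$$
We call $q$ \emph{linearizable} if there are holomorphic coordinates near $0\in\C^2$ in which the level curves of $z_1$, $z_2$ and $q$ are all contained in complex lines.

\begin{lemma}\label{web}
For almost every $(c_{ij})$ the polynomial $q$ is not linearizable.
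\end{lemma}

\begin{proof}
Let $(s,t)$ be linearizing coordinates centered at $0$, and let $g_1,g_2,g_3$ be the functions $z_1,z_2,q$ written in these coordinates. After a linear change we may assume that no level line near the origin is vertical. Then
$$t=\alpha_j(g_j)s+\beta_j(g_j),\qquad j=1,2,3,$$
where $\alpha_j,\beta_j$ are holomorphic germs of one variable, $\beta_j(0)=0$, $\beta_j'(0)\neq0$, and the $\alpha_j(0)$ are distinct. By the implicit function theorem, the $10$-jet of $g_j$ is a holomorphic function of the Taylor coefficients of $\alpha_j$ of orders $0,\dots,9$ and of those of $\beta_j$ of orders $1,\dots,10$. Since $q=g_3\circ(g_1,g_2)^{-1}$, the vector $(c_{ij})$ lies in the image of a fixed holomorphic map from an open subset of $\C^{60}$ to $\C^{63}$. This image has measure zero.
\end{proof}

Fix a non-linearizable $q$ with sufficiently small coefficients $c_{ij}$. On $\C^n$, $n\geq2$, set $f_j=z_j$ for $j\leq n$ and $f_{n+1}=q(z_1,z_2)$. Let $P$ be the connected component containing $0$ of the set
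$$\{z\in\C^n:|f_j(z)|<1,\ j=1,\dots,n+1\}.$$

\begin{proposition}\label{Pconvex}
The exhaustion $u=-\sum_{j=1}^{n+1}\log(1-|f_j|^2)$ of $P$ is strictly convex with respect to a holomorphic affine connection.
\end{proposition}

\begin{proof}
Denote the partial derivatives of $q$ by subscripts, and set
$$h_{n+1}=\frac{q_{12}}{q_1q_2},\qquad h_1=h_{n+1}q_1-\frac{q_{11}}{q_1},\qquad h_2=h_{n+1}q_2-\frac{q_{22}}{q_2},$$
and $h_j=0$ for $3\leq j\leq n$. Since the $c_{ij}$ are small, these functions are holomorphic and bounded by $1/2$ on $P$. Let $\nabla$ be the torsion-free connection with geodesic equations $\ddot z_j=h_j\dot z_j^2$, $j\leq n$. Along a geodesic,
$$\ddot q=(q_{11}+q_1h_1)\dot z_1^2+2q_{12}\dot z_1\dot z_2+(q_{22}+q_2h_2)\dot z_2^2=h_{n+1}\dot q^2.$$
Thus $\ddot f_j=h_j\dot f_j^2$ for all $j\leq n+1$, and
$$(|f_j|^2)''=2|\dot f_j|^2+2\Re(\overline{f_j}h_j\dot f_j^2)\geq|\dot f_j|^2.$$
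The function $\tau\mapsto-\log(1-\tau)$ is convex, with derivative at least $1$ on $[0,1)$. Hence $\nabla^2u(\dot z)\geq\sum_j|\dot f_j|^2\geq|\dot z|^2$.
\end{proof}

We now need two properties of a $\C$-convex domain $Q\subset\C^n$, see \cite[Section 2.3]{APS}. First, every point outside $Q$ lies on a complex affine hyperplane disjoint from $Q$. Second, the image of $Q$ under a nonzero linear form is a simply connected domain in $\C$. Their combination with Koebe's theorem in the next lemma follows \cite{NPZ11}.

\begin{lemma}\label{koebe}
Let $Q\subset\C^n$ be a $\C$-convex domain and let $\varphi\colon\D\to Q$ be holomorphic. Then $\varphi(0)+\zeta\varphi''(0)\in Q$ whenever $|\zeta|<1/16$.
\end{lemma}

\begin{proof}
Set $a=\varphi(0)$, $w=\varphi''(0)$, and assume that $b=a+\zeta w\notin Q$. Choose a linear form $\lambda$ with $\lambda(b)\notin\lambda(Q)$; in particular $\lambda(w)\neq0$. Write $\lambda\circ\varphi=\psi\circ\omega$, where $\psi\colon\D\to\lambda(Q)$ is a Riemann map and $\omega\colon\D\to\D$ fixes $0$. The theorems of Koebe, Bieberbach and Schwarz--Pick give respectively
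$$|\psi'(0)|\leq4|\lambda(b)-\lambda(a)|,\quad|\psi''(0)|\leq4|\psi'(0)|,\quad|\omega''(0)|\leq2(1-|\omega'(0)|^2).$$
Therefore
$$|\lambda(w)|=|\psi''(0)\omega'(0)^2+\psi'(0)\omega''(0)|\leq4|\psi'(0)|\leq16|\zeta||\lambda(w)|,$$
and $|\zeta|\geq1/16$.
\end{proof}

\begin{proposition}\label{obstruction}
There is a compact set $K\subset P$ such that no domain $D'$ with $K\subset D'\subset P$ is biholomorphic to a $\C$-convex domain.
\end{proposition}

\begin{proof}
Otherwise there are domains $D_\nu\subset P$, eventually containing each compact subset of $P$, and biholomorphisms $F_\nu$ from $D_\nu$ onto $\C$-convex domains. Let $\Gamma^\nu=(dF_\nu)^{-1}d^2F_\nu$ be the Christoffel symbols of the pull-back of the standard flat connection.

Let $\sigma\colon\D\to D_\nu$ be holomorphic. Set $z=\sigma(0)$ and $w=\sigma''(0)+\Gamma^\nu_z(\sigma'(0),\sigma'(0))$, so that $(F_\nu\circ\sigma)''(0)=dF_\nu(w)$. By Lemma \ref{koebe} there is a disc in $D_\nu$ centered at $z$ with derivative $w/16$. Composing it with $f_j$ and applying the Schwarz--Pick lemma, we get
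\begin{equation}\label{christoffel}
\big|df_j\big(\sigma''(0)+\Gamma^\nu_z(\sigma'(0),\sigma'(0))\big)\big|\leq16(1-|f_j(z)|^2),\qquad j\leq n+1.
\end{equation}
Taking small affine discs $\sigma$ and $j\leq n$, we see that the $\Gamma^\nu$ are locally uniformly bounded. A subsequence converges to the symbols of a holomorphic connection $\nabla'$ on $P$, which is torsion-free and flat. Inequality \eqref{christoffel} holds for $\nabla'$ and for all discs $\sigma$ with relatively compact image in $P$.

Fix $j$. There is a point $a_j\in\partial P$ at which $|f_j|=1$ and $|f_i|<1$ for $i\neq j$. Indeed, we can take $a_1=e_1-\frac12e_2$, $a_2=e_2-\frac12e_1$, $a_j=e_j$ for $3\leq j\leq n$, and as $a_{n+1}$ the first point of the ray $\R_+(e_1+e_2)$ at which $|q|=1$. Let $Z$ be a holomorphic vector field on $\C^n$ with $df_j(Z)=0$. For a fixed small $\varepsilon>0$ and all $z\in P$ near $a_j$, the complex integral curve $\sigma$ of $\varepsilon Z$ starting at $z$ sends $\overline\D$ into $P$. Applying \eqref{christoffel} to it we obtain
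$$|df_j(\nabla'_ZZ)|\leq16\varepsilon^{-2}(1-|f_j|^2)\quad\text{near }a_j.$$
So the holomorphic function $df_j(\nabla'_ZZ)$ tends to zero on an open piece of the smooth hypersurface $\{|f_j|=1\}$. Hence it vanishes identically on $P$.

Every vector tangent to a level set of $f_j$ in $P$ is a value of such a field $Z$: take constant linear combinations of the fields $(\partial_kf_j)\partial_l-(\partial_lf_j)\partial_k$. Thus the level sets of all the $f_j$ are totally geodesic for $\nabla'$. Since $\nabla'$ is flat and torsion-free, it is the standard connection in suitable holomorphic coordinates near $0$. In these coordinates all the level sets lie in affine hyperplanes. In particular $\{z_3=\dots=z_n=0\}$ is locally an affine plane, on which the level curves of $z_1$, $z_2$ and $q$ are straight. So $q$ is linearizable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
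Let $u$ and $K$ be given by Propositions \ref{Pconvex} and \ref{obstruction}. Choose $c>0$ with $u<c$ on $K$, and set
$$D:=\{u<c\}=\Big\{z\in P:\ (1-|q(z_1,z_2)|^2)\prod_{j=1}^n(1-|z_j|^2)>e^{-c}\Big\}.$$
By the proof of Theorem \ref{connection}, the function $u$ is strictly plurisubharmonic and $du\neq0$ on $\partial D$. So $D$ is a strongly pseudoconvex domain with real-analytic boundary. Property (1) follows from Theorem \ref{connection}(3). Property (2) follows from Proposition \ref{obstruction}, because in any increasing sequence of domains with union $D$ some member contains $K$.

Finally, a $C^2$-small perturbation of $D$ has the form $\{u'<c\}$, where $u'-u$ is $C^2$-small and is supported in a fixed compact subset of $P\setminus K$. Then $u'$ is again a strictly $\nabla$-convex exhaustion of $P$, and $K\subset\{u'<c\}\subset P$. Hence the same argument applies.
\end{proof}

\end{document}
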